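\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Gb}{\bar{G}}
\newcommand{\CALM}{\texttt{CALM}}
\newcommand{\Solve}{\texttt{Solve}}
\newcommand{\rn}[1]{\|#1\|_{(i)}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Diag}{Diag}

\title{CALM: Solving Markov Chains with Polylogarithmically Many\\
Matrix--Vector Products and No Transpose}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized method, \CALM{} (CALibrated Model), for the system $x=b+Px$ when the
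$n\times n$ matrix $P$ is available only through the map $x\mapsto Px$. The sole assumption is that
$\sum_t|P|^t$ has row sums at most $H$. Value iteration needs about $H$ products, and we show that
every deterministic method needs $\Omega(H)$ when $n\ge H^3$. \CALM{} learns a preconditioner from
$\log^{O(1)}(nH)$ products, after which every right-hand side is solved to accuracy $\epsilon$ with
$O(\log(nH/\epsilon))$ more. It never multiplies by $P^\top$, and it needs no symmetry, sparsity or
knowledge of signs. Thus policy evaluation takes polylogarithmically many Bellman backups. Analogous
bounds hold for hitting times, PageRank, stationary distributions and strictly diagonally dominant
systems. The analysis rests on two facts: solutions of the system are nearly low-dimensional when
seen from a single row, and an average of bounded, nearly centered random matrices has small powers
even when its norm is large.
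\end{abstract}

\section{Introduction}

We study the linear system
\begin{equation}\label{eq:main}
(I-P)x=b,\qquad P\in\R^{n\times n},\quad b\in\R^n .
\end{equation}
Let $|P|$ be the matrix of absolute values of the entries of $P$. We assume that its spectral radius
is below one, and write
\[
G=(I-P)^{-1},\qquad \Gb=(I-|P|)^{-1}=\sum_{t\ge0}|P|^t .
\]
We call $\|\Gb\|_\infty$, the largest row sum of $\Gb$, the \emph{horizon} of $P$. An upper bound
$H$ on the horizon is given. The iteration $x\leftarrow b+Px$, known as value iteration or
Richardson's method, reaches error $\epsilon\|b\|_\infty$ in $O(H\log(H/\epsilon))$ steps.

\subsection{One-sided products}

The entries of $P$ are arbitrary real numbers and cannot be read. An oracle returns $Px$ for any
vector $x$ of our choice, and there is no oracle for $P^\top$. We count oracle calls, which we call
\emph{products}, and we work in exact arithmetic. This is the access used by GMRES, by Anderson
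acceleration, and by any solver built around an existing forward code. Our question is whether
the number of products has to grow polynomially with the horizon.

\begin{example}[Markov chains]\label{ex:chains}
Let $T$ be a row-stochastic matrix and let $0<\gamma<1$.
\emph{(i) Policy evaluation.} The value of a reward vector $r$ solves \eqref{eq:main} with
$P=\gamma T$, $b=r$ and $H=1/(1-\gamma)$. One Bellman backup gives one product. A backup does not
give access to $T^\top$.
\emph{(ii) PageRank.} The PageRank vector of a distribution $q$ solves \eqref{eq:main} with
$P=\gamma T^\top$, $b=(1-\gamma)q$ and $H=n/(1-\gamma)$. A product pushes a signed measure forward
by one step.
\end{example}

We show that polylogarithmically many products suffice, and that randomization is essential for
this. Table~\ref{tab:cmp} gives the comparison.

\begin{table}[t]
\centering
\begin{tabular}{|l|c|}
\hline
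Method & Number of products \\ \hline\hline
Reading every column & $n$ \\ \hline
Value iteration & $O(H\log(H/\epsilon))$ \\ \hline
Any deterministic method, $n\ge H^3$, $\epsilon<1/4$ (Theorem~\ref{thm:det}) & $\Omega(H)$ \\ \hline
\CALM{} (Theorem~\ref{thm:main}) & $\log^{O(1)}(nH/\delta)+O(\log(1/\epsilon))$ \\ \hline
\end{tabular}
\caption{Solving \eqref{eq:main} to error $\epsilon\|b\|_\infty$ in the maximum norm. The failure
probability of \CALM{} is $\delta$.}
\label{tab:cmp}
\end{table}

\subsection{Related work}

For discounted problems, methods confined to the span of earlier iterates and their backups
cannot avoid a linear dependence on the horizon \cite{GG,LR}. For general linear systems,
Derezi\'nski, Epperly and Meyer \cite{DEM} prove that randomized methods need
$\Omega(\kappa\log(1/\epsilon))$ products at condition number $\kappa$. Without the transpose, they
prove that $\Omega(n)$ products are needed even for perfectly conditioned matrices. The role of the
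transpose in operator learning is studied in \cite{BHOT}.

When the entries can be read, Laplacian, directed Laplacian and M-matrix systems are solvable in
nearly linear time \cite{ST,CKKPPRS,AJSS}. These solvers manipulate individual edges, which our
oracle does not supply. The closest result with black-box access is due to Jambulapati et
al.~\cite{JLMSST}. They recover preconditioners for \emph{symmetric} structured matrices, including
undirected Laplacians, from polylogarithmically many products. We borrow their plan of learning
preconditioners along a homotopy. Their main tool, matrix multiplicative weights, depends on the
semidefinite order. We know of no published polylogarithmic bound for nonreversible chains.

The closest algorithmic ideas come from dynamic programming. Variance-reduced value iteration
\cite{SWWY} mixes exact products with sampled transitions. Rakhsha et al.\ use an approximate model
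as a preconditioner \cite{RWGF}, and correct a model so that it matches the true expectations of
some basis functions \cite{RKGF}. Their guarantees depend on the quality of the model and of the
basis. We prove that a suitable basis of polylogarithmic size always exists and can be found.

Our correction step projects an estimate onto a set of linear measurements. This is calibration in
survey sampling \cite{DS}, and it is the sketch-and-project step of \cite{GR}, which was combined
with unbiased estimation of gradients in \cite{HMR}. The sketching tools we use are known: Cauchy
sketches \cite{Indyk}, their use for $\ell_1$ subspace embeddings \cite{SW} and for entrywise
$\ell_1$ low-rank approximation \cite{SWZ}, and $\ell_1$ sampling by random rescaling \cite{AKO,JW}.
We prove the versions we need.

\subsection{Outline}

Section~\ref{sec:alg} builds the method, and Section~\ref{sec:analysis} states the main theorem with
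its three ingredients. Section~\ref{sec:chains} treats Markov chains and gives the deterministic
lower bound. Section~\ref{sec:conclusion} discusses limitations and further questions. All proofs
are in the appendix.

\subsection{Notation}

We write $x(j)$ for a coordinate, $\circ$ for the entrywise product, $\one$ for the all-ones vector
and $e_j$ for a standard basis vector. The $i$th row of $P$ is $p_i^\top$, and it defines the seminorm
\[
\rn{z}=\sum_j|P_{ij}|\,|z(j)| .
\]
For $w>0$ let $\|x\|_w=\max_i|x(i)|/w(i)$. The induced matrix norm is
$\|X\|_w=\max_i\sum_j|X_{ij}|w(j)/w(i)$. The $m$th largest singular value is $\sigma_m$. A
\emph{Cauchy vector} has independent standard Cauchy entries. For a failure probability
$\delta\in(0,1)$ we put
\[
Q=\max\{2nH/\delta,\,Q_0\},\qquad L=\lceil\log_2Q\rceil .
\]
Here $Q_0$ is an absolute constant, so large that each of the finitely many fixed polynomials in $L$
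below is at most $Q$. Appendix~\ref{app:notation} lists the other symbols.

\section{The \CALM{} Algorithm}\label{sec:alg}

We will construct a model $\tilde P$ of $P$ and use $M=(I-\tilde P)^{-1}$ in the iteration
\begin{equation}\label{eq:iter}
x^0=0,\qquad x^{a+1}=x^a+M\bigl(b-(I-P)x^a\bigr).
\end{equation}
Each step costs one product. If $X=(\tilde P-P)G$, then $I-\tilde P=(I-X)(I-P)$. Hence a step
multiplies the residual by
\begin{equation}\label{eq:res}
I-(I-P)M=-X(I-X)^{-1},
\end{equation}
and our goal is to make the powers of $X$ small.

The model is built in stages. Within a stage, $P$ denotes a matrix of horizon at most $Q$ with no
zero entries, so that each $\rn{\cdot}$ is a norm. Section~\ref{sec:stages} arranges this.

\subsection{Measuring all rows at once}

A product applies the same linear measurement to every row. Any linear sketch can therefore be run
on all rows together, with shared randomness. We use two sketches.

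\begin{lemma}[Row norms]\label{lem:embed}
Given $Y\in\R^{n\times d}$, one can use $(dL)^{O(1)}$ products to compute matrices
$S_1,\dots,S_n\in\R^{d\times d}$ such that, with probability at least $1-Q^{-4}$,
\begin{equation}\label{eq:embed}
\rn{Y\alpha}\le\|S_i\alpha\|_2\le\kappa_d\rn{Y\alpha}\qquad\text{for all $i$ and all }\alpha\in\R^d .
\end{equation}
Here $\kappa_d=(dL)^{O(1)}$ is a known number, and $\kappa_d\geq1$.
\end{lemma}

\begin{lemma}[Sampling]\label{lem:sample}
Let $0<\beta<1$. There is a distribution over $O(\beta^{-8}\log(2\nu/\beta))$ linear measurements on
$\R^\nu$, with a decoder that always returns an index and a sign, such that the following holds for
every fixed $a\ne0$. With probability at least $1-\beta$ the output is $(J,\sign a(J))$, where $J$ is
a random index with $\Prob(J=j)=|a(j)|/\|a\|_1$.
\end{lemma}

\subsection{Calibrated samples}\label{sec:calibrated}

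Suppose we have chosen a \emph{test space} $\cY\subseteq\R^n$ containing $\one$, with a basis
$Y\in\R^{n\times d}$. We compute $PY$, apply Lemma~\ref{lem:embed}, and set $Z_i=\kappa_dYS_i^{-1}$.
The columns of $Z_i$ form a basis of $\cY$ suited to row $i$:
\begin{equation}\label{eq:Z}
\|\alpha\|_2\le\rn{Z_i\alpha}\le\kappa_d\|\alpha\|_2 .
\end{equation}
Let $\phi_i(j)$ be the $\ell_1$ norm of row $j$ of $Z_i$. It is positive because $\one\in\cY$. Define
\[
[z]_i=\sum_j\phi_i(j)|z(j)|,\qquad \Phi_i=[p_i]_i\le d\kappa_d .
\]

The matrix $A_i=\Diag(p_i)Z_i$ has entrywise $\ell_1$ norm $\Phi_i$. For any
$\Omega\in\R^{n\times d}$, the numbers $\langle\Omega,A_i\rangle$ for all $i$ can be computed from the
$d^2$ products $P(\Omega e_t\circ Ye_{t'})$. So we can sketch all the $A_i$ together. We first take
the median absolute value $\hat\Phi_i$ of $O(L/\beta^2)$ Cauchy measurements of $A_i$ \cite{Indyk}.
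By Hoeffding's inequality, with probability at least $1-Q^{-4}$,
\begin{equation}\label{eq:Phi}
|\hat\Phi_i-\Phi_i|\le\beta\Phi_i\qquad\text{for all }i .
\end{equation}
We also compute $B_i\in\R^{n\times d}$, whose $t$th column minimizes $[z]_i$ subject to
$Z_i^\top z=e_t$. This needs no products.

A \emph{calibrated sample} is now drawn as follows. Apply Lemma~\ref{lem:sample} to every $A_i$, with
one fresh set of measurements. For row $i$ it returns a position $(j,t)$ and a sign $\varsigma$. Put
\begin{equation}\label{eq:sample}
\hat p_i=\varsigma\,\sign\bigl((Z_i)_{jt}\bigr)\frac{\hat\Phi_i}{\phi_i(j)}\,e_j,
\qquad
\tilde p_i=\hat p_i+B_iZ_i^\top(p_i-\hat p_i).
\end{equation}
The vector $Z_i^\top p_i$ is known from $PY$. The sample is the matrix with rows $\tilde p_i^\top$.
Since $Z_i^\top B_i=I$, it agrees with $P$ on $\cY$. Its rows may be strongly correlated.

\subsection{Test vectors and stages}\label{sec:stages}

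The test vectors are solutions of \eqref{eq:main} with weighted Cauchy right-hand sides. They are
computed by a deterministic routine \Solve{}. Given $b$ with $\|b\|_\infty\le Q^{13}$, it returns $y$
with
\begin{equation}\label{eq:solve}
\|b-(I-P)y\|_\infty\le Q^{-24}.
\end{equation}
With $d=\dim\cY\le2kR+1$, the parameters are
\begin{gather*}
m=L+4,\qquad k=26mL,\qquad R=10L,\qquad D=384\kappa_kk^{3/2}L,\qquad D_1=1088kLD,\\
D_2=D_1d\kappa_d(1+d\kappa_d),\qquad \beta=\frac1{160D_2},\qquad N=\lceil7eL(192D_2)^2\rceil .
\end{gather*}
All of these, and $1/\beta$, are at most $L^{O(1)}$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1: one stage of \CALM}
\begin{enumerate}
\item Set $w_1=\one$ and $\cY=\spn\{\one\}$.
\item For $\ell=1,\dots,R$:
\begin{enumerate}
\item Draw Cauchy vectors $c_1,\dots,c_{2k}$. Abort if some $\|c_t\|_\infty>Q^6$ or if
$\|w_\ell\|_\infty>Q^7$.
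\item Add the vectors $y_t=\Solve(w_\ell\circ c_t)$, $t=1,\dots,2k$, to $\cY$.
\item Apply Lemma~\ref{lem:embed} to $[y_1,\dots,y_k]$, and set
$w_{\ell+1}(i)=Q^{-10}+\sigma_m(S_i)/D$ for each $i$.
\end{enumerate}
\item Compute $Z_i$, $\hat\Phi_i$ and $B_i$ for the space $\cY$, as in Section~\ref{sec:calibrated}.
\item Let $\tilde P$ be the average of $N$ independent calibrated samples.
Return $M=(I-\tilde P)^{-1}$.
\end{enumerate}
The algorithm also aborts if a required inverse does not exist.
\end{minipage}}
\end{center}

A homotopy supplies \Solve{}. Let $P$ be the input matrix, draw $\eta$ uniformly from $(0,Q^{-36})$,
and put
\begin{equation}\label{eq:homotopy}
P^+=P+\eta\one\one^\top,\qquad P_s=(1-2^{-s})P^+ .
\end{equation}
A product with $P_s$ costs one product with $P$. \CALM{} starts from $M_0=I$. For $s=1,\dots,35L$ it
runs Algorithm~1 on $P_s$ to obtain $M_s$, and it outputs the last of these matrices. In stage $s$,
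\Solve{} is implemented with $M_{s-1}$ and costs $O(L^2)$ products (Appendix~\ref{app:main}). Each
$M_s$ is an explicit matrix, so the costs of the stages add.

\subsection{\CALM{} versus a sampled model}

Suppose that $P=\gamma T$ and that we sample one transition per row without calibration. The error
$\tilde P-P$ can then have norm of order one, and multiplication by $G$ can enlarge it by a factor of
order $H$. Calibration reduces this factor to $L^{O(1)}$ in a suitable norm, and averaging removes
what is left.

\section{Convergence of \CALM{} for General Matrices}\label{sec:analysis}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $P\in\R^{n\times n}$ have horizon at most $H$. \CALM{} makes $L^{O(1)}$ products with $P$ and,
with probability at least $1-\delta$, returns a matrix $M$ such that
\[
\bigl\|(I-(I-P)M)^a\bigr\|_\infty\le Q^{15}\,2^{-a}\qquad\text{for all }a\ge0 .
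\]
On this event, for every $b$ and every $\epsilon\in(0,1)$, iteration \eqref{eq:iter} reaches
$\|x^a-Gb\|_\infty\le\epsilon\|b\|_\infty$ after $O(\log(Q/\epsilon))$ further products.
\end{theorem}

The right-hand sides may be chosen after $M$ is known. Since $P$ may have entries of both signs, the
theorem also covers the following class.

\begin{corollary}\label{cor:dd}
Let $A\in\R^{n\times n}$ satisfy $|A_{ii}|\le\lambda$ and $|A_{ii}|-\sum_{j\ne i}|A_{ij}|\ge\mu>0$ for
all $i$, where $\lambda$ and $\mu$ are known. With probability at least $1-\delta$, the system $Ax=b$
can be solved to relative error $\epsilon$ in the maximum norm using
$\log^{O(1)}(2n\lambda/(\mu\delta))+O(\log(1/\epsilon))$ products with $A$.
\end{corollary}

\subsection{Three ingredients}

The first lemma is deterministic. It says that a family of solutions cannot keep varying in many
independent directions from one step to the next. If it did, we could reweight the transitions so
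that one combination of the solutions drifts out of its range.

\begin{lemma}[Local dimension]\label{lem:dimension}
Let $F\in\R^{n\times k}$ and $Y=GF$. Let $f>0$ be a vector such that $f(j)$ is at least the Euclidean
norm of row $j$ of $F$. Let $\theta\ge0$ be a vector such that, for each $i$, there is an
$m$-dimensional subspace of $\R^k$ on which $\rn{Y\alpha}\ge\theta(i)\|\alpha\|_2$. Then, entrywise,
\[
\Gb\theta\le48\sqrt k\;\Gb f .
\]
\end{lemma}

The factor does not involve the horizon. Cauchy right-hand sides turn this statement about $k$
solutions into one about all solutions. Define
\[
\psi_i(j)=\max\{|z(j)|:z\in\cY,\ \rn z\le1\}.
\]

\begin{lemma}[Test space]\label{lem:test}
With probability at least $1-Q^{-3}$, step~2 of Algorithm~1 does not abort and
$w=\sum_{\ell=1}^Rw_\ell$ has the following properties. First, $\one\le w\le Q^8\one$. Second, for
every $i$ and every vector $x$ orthogonal to $\cY$,
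\begin{equation}\label{eq:test}
\|w\circ G^\top x\|_1\le D_1\,w(i)\sum_j\psi_i(j)|x(j)| .
\end{equation}
\end{lemma}

We will apply this with $x=\tilde p_i-p_i$ to bound the error of one sample. Averaging need not reduce
that bound in norm: a few samples from a diffuse distribution remain far from it in $\ell_1$.
Averaging does reduce the powers.

\begin{lemma}[Averaging]\label{lem:average}
Let $X_1,\dots,X_N\in\R^{n\times n}$ be independent and identically distributed. Suppose that
$\|X_t\|_\infty\le K$ always, where $K\ge1$, and that $\|\E X_t\|_\infty\le1/32$. If
$N\ge7eL(64K)^2$, then with probability at least $1-Q^{-4}$ their average $X$ satisfies
$\|X^a\|_\infty\le Q^74^{-a}$ for all $a\ge0$.
\end{lemma}

\section{Convergence of \CALM{} for Markov Chains}\label{sec:chains}

\subsection{Randomized upper bounds}

\begin{corollary}\label{cor:chains}
Let $T$ be any row-stochastic $n\times n$ matrix. Each task below can be done with probability at
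least $1-\delta$ using $\log^{O(1)}(2n\tau/(\epsilon\delta))$ products of the stated kind.
\begin{itemize}
\item[(i)] Products with $T$ only: the discounted value of a reward $r$ to error
$\epsilon\|r\|_\infty$ in the maximum norm, where $\tau=1/(1-\gamma)$.
\item[(ii)] Products with $T$ only: all expected hitting times of a given set to additive error
$\epsilon$, where $\tau\geq1$ is a known upper bound on these times.
\item[(iii)] Products with $T^\top$ only: a PageRank vector to $\ell_1$ error $\epsilon$, where
$\tau=1/(1-\gamma)$.
\item[(iv)] Products with $T^\top$ only: the stationary distribution to $\ell_1$ error $\epsilon$,
where the positive integer $\tau$ is a known upper bound on the mixing time to total variation
distance $1/4$.
\end{itemize}
\end{corollary}

\subsection{Deterministic lower bound}

The next theorem makes no span assumption. Together with Corollary~\ref{cor:chains}, it shows that
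randomization gives an exponential saving.

\begin{theorem}\label{thm:det}
Let $H\ge4$, $\gamma=1-1/H$ and $n\ge H^3$. There is a reward $r$ with $\|r\|_\infty=1$ such that
every deterministic algorithm making at most $H/2-1$ products with $T$ has, for some row-stochastic
$T$, error at least $1/4$ in the maximum norm in estimating $(I-\gamma T)^{-1}r$.
\end{theorem}

\section{Conclusions and Extensions}\label{sec:conclusion}

\subsection{Conclusions}

The randomized one-sided matrix--vector complexity of \eqref{eq:main} is polylogarithmic in the
dimension, the horizon and the inverse accuracy. This is a result about oracle complexity. The proof
as written gives an exponent of several hundred. Between products, \CALM{} does dense linear algebra
and solves linear programs of polynomial size. We make no claim about practical speed or about
rounding errors.

\subsection{Extensions}

\paragraph{Arithmetic cost.} It would be useful to keep the number of products polylogarithmic while
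making the remaining work nearly linear in $n$. The optimal power of the logarithm is also unknown.

\paragraph{Transient behavior.} Our method computes resolvents. We do not know whether $T^tx$ can be
approximated to constant accuracy with $\log^{O(1)}(nt)$ products.

\appendix
\part*{Appendix}

\section{Proofs for Section~\ref{sec:alg}}

We use two groups of standard facts.

\emph{Cauchy variables.} If $c$ is a Cauchy vector and $a$ is fixed, then $a^\top c$ has the law of
$\|a\|_1C$ with $C$ standard Cauchy. For $x\ge1$,
\[
\Prob(C\ge1)=\tfrac14,\quad \Prob(|C|>x)\le\tfrac2{\pi x},\quad
\E\min\{|C|,x\}\le1+\tfrac2\pi\ln x,\quad \E|C|^{-1/2}=\sqrt2 .
\]

\emph{Auerbach's lemma.} Every finite-dimensional normed space has a basis of unit vectors whose
coordinate functionals have norm one. By the Hahn--Banach theorem, a $d$-dimensional subspace $V$ of a
normed space is therefore the range of a projection $\Lambda$ of norm at most $d$. Such a projection
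satisfies
\begin{equation}\label{eq:auerbach}
\|z-\Lambda z\|\le(d+1)\operatorname{dist}(z,V).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:embed}}

Fix $i$ and write $N_i(\alpha)=\rn{Y\alpha}$. For a Cauchy vector $c$, the $d$ products
$P(c\circ Ye_t)$ give the vector $x=Y^\top(c\circ p_i)$. For each $\alpha$, the number $x^\top\alpha$
has the law of $N_i(\alpha)C$. A \emph{batch} consists of $\nu=O(d+L)$ independent vectors of this
kind, and it defines $q(\alpha)=(\sum_x(x^\top\alpha)^2)^{1/2}$.

The $\varepsilon$-net theorem \cite{BEHW} says that, with probability at least $1-\zeta$, a sample of
size $O(d+\log(1/\zeta))$ from any distribution on $\R^d$ meets every halfspace of probability at
least $1/4$. Apply it to the halfspaces $\{x:x^\top\alpha\ge N_i(\alpha)\}$. With probability at
least $1-Q^{-7}$ we get $q\ge N_i$ everywhere.

Next take an Auerbach basis $\alpha_1,\alpha_2,\dots$ for $N_i$ modulo its kernel. Every $x$
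annihilates that kernel. With probability at least $1-1/\pi>1/2$, all the numbers $|x^\top\alpha_t|$ in
the batch are at most $2\nu d$. In that case $q\le2(\nu d)^2N_i$ everywhere.

Take $6L$ independent batches and define the positive semidefinite quadratic form
\[
\|S_i\alpha\|_2^2=6L\,\min\Bigl\{\sum_{h=1}^{6L}q_h(\alpha^h)^2:\ \sum_h\alpha^h=\alpha\Bigr\}.
\]
Except with probability $6LQ^{-7}+2^{-6L}\le Q^{-5}$, every batch obeys the lower bound and some batch
obeys the upper bound. The triangle and Cauchy--Schwarz inequalities then give
$N_i(\alpha)\le\|S_i\alpha\|_2$. Also $\|S_i\alpha\|_2\le\sqrt{6L}\min_hq_h(\alpha)$. So
\eqref{eq:embed} holds for row $i$ with $\kappa_d=2\sqrt{6L}(\nu d)^2$. A union bound over the rows
finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:sample}}

Let $\zeta=\beta/5$. Draw independent standard exponential variables $\chi_j$ and put
$z(j)=a(j)/\chi_j$. Measure $\omega^\top z$ for $h$ independent uniform sign vectors $\omega$, and let
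$\hat z$ be the average of the vectors $(\omega^\top z)\omega$. The decoder returns an index
maximizing $|\hat z(j)|$, with the sign of that entry.

By scaling, assume that $\|a\|_1=1$. Let $t_1<t_2$ be the two smallest of the numbers $\chi_j/|a(j)|$,
with $t_2=\infty$ if $a$ has only one nonzero entry. The index $J$ attaining $t_1$ has the required
law. The variable $t_1$ is standard exponential, and given $J$ the gap $t_2-t_1$ is exponential with
rate at most one. Since $\Prob(|z(j)|>x)\le|a(j)|/x$, we have
$\E\sum_j\min\{z(j)^2,\zeta^{-2}\}\le2/\zeta$. So with probability at least $1-4\zeta$,
\[
\zeta\le t_1\le1/\zeta,\qquad t_2-t_1\ge\zeta,\qquad \|z\|_2\le\sqrt2/\zeta .
\]
Then $|z(J)|$ exceeds both zero and every other $|z(j)|$ by at least $1/t_1-1/t_2\ge\zeta^3/2$.

Given $z$, each $\hat z(j)-z(j)$ is a sum of independent random signs whose squared coefficients add
up to at most $\|z\|_2^2/h$. For $h=O(\zeta^{-8}\log(2\nu/\zeta))$, Hoeffding's inequality gives
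$\|\hat z-z\|_\infty\le\zeta^4\|z\|_2/8$ with probability at least $1-\zeta$. This is less than
$\zeta^3/4$, so the index and the sign are correct. \qed

\section{Proofs for Section~\ref{sec:analysis}}

\subsection{Proof of Lemma~\ref{lem:dimension}}

We first pass to the usual double cover \cite{Gremban}. Let $P_+$ and $P_-$ be the positive and
negative parts of $P$. Replace $P$, $F$, $f$ and $\theta$ by
\[
\begin{pmatrix}P_+&P_-\\P_-&P_+\end{pmatrix},\qquad
\begin{pmatrix}F\\-F\end{pmatrix},\qquad
\begin{pmatrix}f\\f\end{pmatrix},\qquad
\begin{pmatrix}\theta\\\theta\end{pmatrix}.
\]
The new matrix acts as $P$ on vectors $(x,-x)$ and as $|P|$ on vectors $(x,x)$. The numbers
$\rn{Y\alpha}$ do not change. Hence it suffices to prove the lemma for a nonnegative matrix $P$ with
at most $2Q$ rows, for which $G=\Gb$. Put
\[
u=G\theta,\qquad h=Gf>0 .
\]

\emph{Step 1: a combination that varies at every row.} Let $\Delta_i(\alpha)$ be the distance from
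$Y\alpha$ to $\spn\{u,h\}$ in $\rn{\cdot}$. This is a seminorm in $\alpha$. Restrict all vectors to
the support of row $i$, where $\rn{\cdot}$ is a norm, and let $\Lambda$ be an Auerbach projection onto
$\spn\{u,h\}$. In the subspace given by the hypothesis, the equation $\Lambda Y\alpha=0$ defines a
subspace $V_i$ of dimension at least $m-2$. By \eqref{eq:auerbach},
\[
\Delta_i(\alpha)\ge\tfrac13\rn{Y\alpha}\ge\tfrac13\theta(i)\|\alpha\|_2\qquad(\alpha\in V_i).
\]
Thus the set $\{\alpha:\Delta_i(\alpha)<\theta(i)/12\}$ meets each translate of $V_i$ in a set of
diameter at most $1/2$. Such a set lies in a cube of side $1/2$. So a standard Gaussian
$\alpha\in\R^k$ has $\Delta_i(\alpha)<\theta(i)/12$ with probability at most $2^{-(m-2)}\le1/(4Q)$.
Also $\Prob(\|\alpha\|_2>2\sqrt k)\le1/4$. By a union bound, we can fix $\alpha$ with
\[
\|\alpha\|_2\le2\sqrt k,\qquad \Delta_i(\alpha)\ge\theta(i)/12\quad\text{for all }i .
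\]
Let $y=Y\alpha$. Then $|F\alpha|\le2\sqrt kf$, and so $|y|\le2\sqrt kh$.

\emph{Step 2: reweighting.} By $\ell_1$ duality, for each $i$ there are numbers $g_{ij}\in[-1,1]$ with
\[
\sum_jP_{ij}g_{ij}u(j)=\sum_jP_{ij}g_{ij}h(j)=0,\qquad \sum_jP_{ij}g_{ij}y(j)=\Delta_i(\alpha).
\]
The matrix $P'_{ij}=P_{ij}(1+g_{ij})$ is nonnegative, and
\[
(I-P')u=\theta,\qquad (I-P')h=f,\qquad (I-P')y\le2\sqrt kf-\theta/12 .
\]
Since $h>0$ and $P'h<h$, the spectral radius of $P'$ is below one. Hence $(I-P')^{-1}$ exists and is
nonnegative. Applying it to the last inequality gives $y\le2\sqrt kh-u/12$. As $y\ge-2\sqrt kh$, we
conclude that $u\le48\sqrt kh$. \qed

\subsection{Proof of Lemma~\ref{lem:test}}

Consider round $\ell$, condition on the earlier rounds, and suppose that $\|w_\ell\|_\infty\le Q^7$.
Put $W=\Diag(w_\ell)$ and $Y=[y_1,\dots,y_k]$. Since $w_\ell\ge Q^{-10}\one$, \eqref{eq:solve} gives
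\[
y_t=GW\hat c_t,\qquad \|\hat c_t-c_t\|_\infty\le\xi,\qquad \xi=Q^{-14},
\]
where $\hat c_t$ is a function of $c_t$. For the analysis, put $\hat c_t=c_t$ when
$\|c_t\|_\infty>Q^6$. Then $y_t$ is always defined, and we do not have to condition on the absence of
an abort. The probability that some $c_t$ is this large is at most $2knQ^{-6}\le Q^{-4}$.

Fix a row $i$. For a matrix $E$ with rows $E_j$, let
\[
\tau(E)=\sum_j|P_{ij}|\,\|E_j\|_1 .
\]
Let $E^*=GW-Y\Gamma^*$ minimize $\tau(GW-Y\Gamma)$ over $\Gamma\in\R^{k\times n}$, and put
$\tau^*=\tau(E^*)$.

\emph{Step 1: the computed weight controls $\tau^*$.} For $t\le k$, let $d_t$ be the distance in
$\rn{\cdot}$ from $y_t$ to the span of $y_1,\dots,y_{t-1}$. Let $\Lambda_t$ be an Auerbach projection
onto that span, chosen as a function of $c_1,\dots,c_{t-1}$. The matrix $E^t=(I-\Lambda_t)GW$ has the
form $GW-Y\Gamma$, so $\tau(E^t)\ge\tau^*$. Define $\rho_t=\rn{E^tc_t}/\tau(E^t)$, or $\rho_t=1$ if
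$E^t=0$. By \eqref{eq:auerbach},
\[
k\,d_t\ge\rn{E^t\hat c_t}\ge(\rho_t-\xi)\,\tau(E^t).
\]

Given $c_1,\dots,c_{t-1}$ with $E^t\neq0$, the variable $\rho_t$ is a convex combination of absolute
values of standard Cauchy variables. These may be dependent, but convexity of $x^{-1/2}$ still gives
$\E[\rho_t^{-1/2}\mid c_1,\dots,c_{t-1}]\le\sqrt2$. Markov's inequality yields
\[
\Prob\Bigl(\prod_{t\le k}\rho_t<8^{-k}\Bigr)\le2^{-k},\qquad \Prob(\rho_t<2\xi)\le2\sqrt\xi .
\]
So, except with probability $n(2^{-k}+2kQ^{-7})\le Q^{-4}$, every row satisfies
\begin{equation}\label{eq:volume}
\prod_{t\le k}d_t\ge\Bigl(\frac{\tau^*}{16k}\Bigr)^k .
\end{equation}

Now suppose that the round does not abort and that \eqref{eq:embed} holds. The Euclidean distance from
column $t$ of $S_i$ to the span of the earlier columns is at least $d_t$. Hence
$|\det S_i|\ge\prod_td_t$. Both $\|G\|_\infty$ and $\|P\|_\infty$ are at most $Q$, so
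$\|y_t\|_\infty\le2Q^{14}$ and $\sigma_1(S_i)\le2\kappa_k\sqrt kQ^{15}\le Q^{16}$. Writing
$\sigma=\sigma_m(S_i)+Q^{-10}$, we get
\[
|\det S_i|\le Q^{16(m-1)}\sigma^{k-m+1}\le Q^{26m}\sigma^k\le(2\sigma)^k .
\]
Comparing with \eqref{eq:volume}, we obtain
\begin{equation}\label{eq:tau}
\tau^*\le32k\sigma\le32kD\,w_{\ell+1}(i).
\end{equation}

\emph{Step 2: a bound on each row of $E^*$.} The vectors $c_{k+1},\dots,c_{2k}$ are independent of
$E^*$. For $t>k$, the vector $z_t=E^*\hat c_t=y_t-Y\Gamma^*\hat c_t$ lies in $\cY$.

The number $\rn{E^*c_t}$ is a combination of at most $n$ absolute values of standard Cauchy variables,
with nonnegative coefficients of sum $\tau^*$. With probability at least $7/8$, none of these variables
exceeds $Q^2$. Truncated at $Q^2$, each has mean at most $2L$. So $\rn{E^*c_t}\le16L\tau^*$ with
probability at least $3/4$. For a fixed $j$ we also have $|(E^*c_t)(j)|\ge\|E^*_j\|_1$ with
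probability at least $1/2$. Hence, with probability at least $1/4$,
\[
\rn{z_t}\le17L\tau^*\qquad\text{and}\qquad|z_t(j)|\ge\tfrac12\|E^*_j\|_1 .
\]
Except with probability $n^2(3/4)^k\le Q^{-4}$, every pair $(i,j)$ has such a $t$. The definition of
$\psi_i$ then gives $\|E^*_j\|_1\le34L\tau^*\psi_i(j)$. Later rounds only enlarge $\cY$ and $\psi_i$,
so this remains true.

If $x\perp\cY$, then $x^\top GW=x^\top E^*$. Using \eqref{eq:tau},
\begin{equation}\label{eq:round}
\|w_\ell\circ G^\top x\|_1\le\sum_j|x(j)|\,\|E^*_j\|_1\le D_1\,w_{\ell+1}(i)\sum_j\psi_i(j)|x(j)| .
\end{equation}

\emph{Step 3: the weights decay.} Suppose again that the round does not abort and that
\eqref{eq:embed} holds. Apply Lemma~\ref{lem:dimension} with $F=W[\hat c_1,\dots,\hat c_k]$ and
\[
\theta(i)=\sigma_m(S_i)/\kappa_k,\qquad
f(j)=w_\ell(j)\sum_{t\le k}\bigl(1+\min\{|c_t(j)|,Q^6\}\bigr).
\]
The required subspace is spanned by the top $m$ right singular vectors of $S_i$. Since
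$\one^\top\Gb\one\le Q^2$, we get
\[
\one^\top\Gb w_{\ell+1}\le Q^{-8}+\frac{48\kappa_k\sqrt k}{D}\,\one^\top\Gb f .
\]
Given the earlier rounds, $\E f\le4kLw_\ell$.

Let $\mu_\ell=\one^\top\Gb w_\ell$ if no earlier round aborted or violated \eqref{eq:embed}, and let
$\mu_\ell=0$ otherwise. The choice of $D$ gives $\E\mu_{\ell+1}\le Q^{-8}+\frac12\E\mu_\ell$. Therefore
\[
\E\mu_\ell\le2Q^{-8}+2^{1-\ell}Q^2 .
\]
By Markov's inequality, $\Prob(\mu_\ell>Q^7)\le2Q^{-5}$ and $\Prob(\mu_{R+1}>1)\le3Q^{-8}$. Note also
that $\|w_\ell\|_\infty\le\one^\top\Gb w_\ell$, because $\Gb\ge I$ entrywise.

The failure probabilities over all rounds add up to $O(LQ^{-4})\le Q^{-3}$. Outside these events no
round aborts, $\one\le w\le RQ^7\one\le Q^8\one$, and $w_{R+1}\le\one=w_1$. The last inequality gives
$\sum_{\ell\le R}w_{\ell+1}\le w$. Summing \eqref{eq:round} over $\ell$ proves \eqref{eq:test}. \qed

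\subsection{Proof of Lemma~\ref{lem:average}}

We use the moment method. Write $X=\Delta+\Xi$, where $\Delta=\E X_1$ and $\Xi$ is the average of the
centered matrices $X_t-\Delta$. Each of these has norm at most $2K$. For $a\le7L$, expand $X^a$ into
$2^a$ words in $\Delta$ and $\Xi$.

Take a word with $h\ge1$ factors $\Xi$, and square one of its entries. The result is an average of
$N^{2h}$ terms, indexed by the sequences in $\{1,\dots,N\}^{2h}$. Each term is at most
$32^{-2(a-h)}(2K)^{2h}$ in absolute value. It has mean zero if some index occurs exactly once. The
remaining sequences use at most $h$ distinct indices, so their fraction is at most
$\binom Nh(h/N)^{2h}\le(eh/N)^h$. The entry therefore has $L^2$ norm at most
\[
32^{-(a-h)}\bigl(2K\sqrt{eh/N}\bigr)^h\le32^{-a}.
\]
The same bound is immediate for $h=0$. Summing over words and entries gives
$\E\|X^a\|_\infty\le n^216^{-a}$.

Hence $\E\sum_{a=0}^{7L}8^a\|X^a\|_\infty\le2Q^2$. With probability at least $1-Q^{-4}$, we thus have
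$\|X^a\|_\infty\le Q^78^{-a}$ for all $a\le7L$. In particular $\|X^{7L}\|_\infty\le4^{-7L}$. For a
general $a$, divide by $7L$ with remainder and use submultiplicativity. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

We first analyze a single stage.

\begin{lemma}\label{lem:stage}
Let $P$ have horizon at most $Q$ and no zero entries, and let \Solve{} satisfy \eqref{eq:solve}.
Algorithm~1 uses $L^{O(1)}$ products and calls to \Solve{}. With probability at least $1-Q^{-2}$, its
output has $\|M\|_\infty\le Q^{17}$, and there is a norm $\|\cdot\|_*$ on $\R^n$ with
\[
\|x\|_\infty\le\|x\|_*\le Q^{15}\|x\|_\infty\quad\text{for all }x,\qquad \|I-(I-P)M\|_*\le\tfrac13 .
\]
\end{lemma}

\begin{proof}
The count follows from the choice of parameters. Condition on steps 1--3, and suppose that the
conclusion of Lemma~\ref{lem:test} holds, along with \eqref{eq:Z} and \eqref{eq:Phi}. If $z=Z_i\alpha$,
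then $|z(j)|\le\phi_i(j)\|\alpha\|_2\le\phi_i(j)\rn z$. So $\psi_i\le\phi_i$, and \eqref{eq:test} gives
\begin{equation}\label{eq:test2}
\|w\circ G^\top x\|_1\le D_1w(i)\,[x]_i\qquad(x\perp\cY).
\end{equation}

\emph{The raw sample.} Always $[\hat p_i]_i\le\hat\Phi_i\le2\Phi_i$. If the sampler were exact and
$\hat\Phi_i=\Phi_i$, the mean of $\hat p_i$ would be
\[
\sum_{j,t}|P_{ij}|\,|(Z_i)_{jt}|\,\frac{\sign(P_{ij})}{\phi_i(j)}\,e_j=p_i .
\]
Lemma~\ref{lem:sample} and \eqref{eq:Phi} therefore give
\[
[\hat p_i-p_i]_i\le3\Phi_i,\qquad[\E\hat p_i-p_i]_i\le2\beta\hat\Phi_i+\beta\Phi_i\le5\beta\Phi_i .
\]

\emph{The correction.} By \eqref{eq:Z}, the functional $Z_i\alpha\mapsto\alpha(t)$ has norm at most one
with respect to $\rn{\cdot}$. By the Hahn--Banach theorem there is $g\in[-1,1]^n$ with
$Z_i^\top(p_i\circ g)=e_t$. So every column of $B_i$ has $[\,\cdot\,]_i$ at most $\Phi_i$. Since
$\|Z_i^\top z\|_1\le[z]_i$, the matrix $I-B_iZ_i^\top$ has norm at most $1+\Phi_i$ with respect to
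$[\,\cdot\,]_i$. Its range is orthogonal to $\cY$, and by \eqref{eq:sample},
\[
\tilde p_i-p_i=(I-B_iZ_i^\top)(\hat p_i-p_i).
\]

\emph{The average.} Let $\tilde P_1,\dots,\tilde P_N$ be the calibrated samples, and let
$X_t=(\tilde P_t-P)G$. Apply \eqref{eq:test2} to $\tilde p_i-p_i$ and to its mean, for each $i$. This
gives
\[
\|X_t\|_w\le3D_2,\qquad\|\E X_t\|_w\le5\beta D_2=\tfrac1{32}.
\]
Under our conditioning the $X_t$ are independent and identically distributed. Apply
Lemma~\ref{lem:average} to the matrices $\Diag(w)^{-1}X_t\Diag(w)$, with $K=3D_2$. As
$\one\le w\le Q^8\one$, the matrix $X=(\tilde P-P)G$ satisfies $\|X^a\|_\infty\le Q^{15}4^{-a}$ for
all $a$. The total failure probability is at most $Q^{-3}+3Q^{-4}\le Q^{-2}$.

Define $\|x\|_*=\sup_{a\ge0}4^a\|X^ax\|_\infty$. This norm has the stated bounds, and
$\|X\|_*\le1/4$. So $M=G(I-X)^{-1}$ exists, and $\|M\|_\infty\le\frac43Q^{16}\le Q^{17}$. Finally,
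\eqref{eq:res} gives $\|I-(I-P)M\|_*\le1/3$.
\end{proof}

Now let $P$ be the input matrix and let $v=\Gb\one$. Then $\one\le v\le H\one$ and $|P|v=v-\one$. The
matrix $P^+$ in \eqref{eq:homotopy} almost surely has no zero entries, and $|P^+|v\le v-\frac12\one$.
Hence $P^+$ and all the $P_s$ have horizon at most $2H\le Q$, and $\|P^+\|_v\le1$. With
$G_s=(I-P_s)^{-1}$, it follows that
\begin{equation}\label{eq:step}
\|G_s\|_v\le2^s,\qquad\|(P_{s+1}-P_s)G_s\|_v\le\tfrac12 .
\end{equation}

\emph{Implementing \Solve{}.} Suppose that $M_s$ satisfies the conclusion of Lemma~\ref{lem:stage} for
$P_s$. This is true for $M_0=I$, since $P_0=0$. Let $r$ be the residual of a current approximation
to $G_{s+1}b$. Using $O(L)$ steps of \eqref{eq:iter} for $P_s$, find $z$ such that $r'=r-(I-P_s)z$ has
$\|r'\|_\infty\le\|r\|_\infty/(8H)$. Then $\|r'\|_v\le\|r\|_v/8$. Add $z$ to the approximation. The new
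residual is
\[
r'+(P_{s+1}-P_s)G_s(r-r').
\]
By \eqref{eq:step}, its $v$-norm is at most $\frac{11}{16}\|r\|_v$. Starting from zero, $O(L)$
repetitions achieve \eqref{eq:solve} for $P_{s+1}$. The routine is deterministic given $M_s$, does not
need to know $v$, and uses $O(L^2)$ products.

By induction, all $35L$ stages succeed with probability at least $1-35LQ^{-2}\ge1-\delta$. Together
they use $L^{O(1)}$ products.

\emph{Returning to $P$.} Let $s=35L$ and $M=M_s$. Then
$\|P-P_s\|_\infty\le n\eta+2^{-s}Q\le Q^{-33}$. In the norm given by Lemma~\ref{lem:stage} for the last
stage,
\[
\|I-(I-P)M\|_*\le\tfrac13+Q^{15}\cdot Q^{-33}\cdot Q^{17}\le\tfrac12 .
\]
This proves the bound on the powers. The error of $x^a$ is at most $H$ times its residual in the
maximum norm, so $\|x^a-Gb\|_\infty\le Q^{16}2^{-a}\|b\|_\infty$. \qed

\subsection{Proof of Corollary~\ref{cor:dd}}

By strict dominance, $(A\one)(i)$ has the sign of $A_{ii}$. So one product gives
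$\Sigma=\Diag(\sign A_{ii})$. Let $P=I-\Sigma A/\lambda$. The row sums of $|P|$ are at most
$1-\mu/\lambda$, so its horizon is at most $\lambda/\mu$. The system becomes
$(I-P)x=\Sigma b/\lambda$. Its right-hand side has maximum norm at most $2\|x\|_\infty$. Apply
Theorem~\ref{thm:main} with accuracy $\epsilon/2$. \qed

\section{Proofs for Section~\ref{sec:chains}}

\subsection{Proof of Corollary~\ref{cor:chains}}

Parts (i) and (iii) follow from Example~\ref{ex:chains} and Theorem~\ref{thm:main}, with accuracy
$\epsilon/n$ in (iii). For (ii), let $P$ be the restriction of $T$ to the states outside the target
set. The vector of hitting times is $G\one$, and its largest entry is the horizon.

For (iv), let $\pi$ be the stationary distribution. Every distribution $q$ satisfies
$\|(T^\top)^tq-\pi\|_1\le2\cdot2^{-\lfloor t/\tau\rfloor}$. So the PageRank vector
$(1-\gamma)\sum_t\gamma^t(T^\top)^tq$ is within $4(1-\gamma)\tau$ of $\pi$ in $\ell_1$. Take
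$1-\gamma=\epsilon/(8\tau)$ and use (iii) with accuracy $\epsilon/2$. \qed

\subsection{Proof of Theorem~\ref{thm:det}}

Let $q=\lfloor H/2\rfloor-1$. We may assume that the algorithm makes exactly $q$ products. Use layers
$0,\dots,q+1$, each with $\nu=q(q+3)$ states. This takes at most $H^3$ states, and any others are made
absorbing with zero reward.

Layer $\ell$ carries a vector $z_\ell\in[-1,1]^\nu$ with zero sum. Since $\nu$ is even, we can fix
$z_0\in\{\pm1\}^\nu$. A state in layer $0$ moves uniformly within layer $0$. For $\ell\ge1$, state $i$
of layer $\ell$ moves to state $j$ of layer $\ell-1$ with probability
$(1+z_\ell(i)z_{\ell-1}(j))/\nu$. The reward is $z_0$ on layer $0$ and zero elsewhere. Writing
$x_\ell$ for the part of $x$ on layer $\ell$, we have
\begin{equation}\label{eq:layer}
(Tx)_\ell=\frac{\one^\top x_{\ell-1}}\nu\,\one+\frac{z_{\ell-1}^\top x_{\ell-1}}\nu\,z_\ell
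\qquad(\ell\ge1).
\end{equation}
The value on layer $\ell$ is therefore $\gamma^\ell\bigl(\prod_{t<\ell}\|z_t\|_2^2/\nu\bigr)z_\ell$.

We choose $z_t$ when the $t$th query arrives. Consider the vectors in $[-1,1]^\nu$ that are orthogonal
to $\one$ and to the layer-$t$ parts of the first $t$ queries. Let $z_t$ be a vertex of this polytope.
At most $t+1$ of its entries differ from $\pm1$. On layers $\ell\le t$, answer the query using the
transitions already fixed. On layers $\ell>t$, answer with the first term of \eqref{eq:layer} alone.
This agrees with the final matrix, because each of $z_t,\dots,z_q$ is chosen orthogonal to the
corresponding part of this query.

After $q$ queries, both choices $z_{q+1}=\pm z_0$ agree with all the answers. They give opposite
values on the last layer, and each entry has magnitude at least
\[
\gamma^{q+1}\prod_{t=1}^q\Bigl(1-\frac{t+1}\nu\Bigr)
\ge\Bigl(1-\frac{q+1}H\Bigr)\Bigl(1-\frac{q(q+3)}{2\nu}\Bigr)\ge\frac14 .
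\]
The output is the same in both cases, so its error is at least $1/4$ in one of them. \qed

\section{Frequently Used Notation}\label{app:notation}

\begin{center}
\begin{tabular}{|c|l|}
\hline
$G,\ \Gb$ & $(I-P)^{-1}$ and $(I-|P|)^{-1}$ \\
$H,\ Q,\ L$ & Horizon bound, $\max\{2nH/\delta,Q_0\}$, and $\lceil\log_2Q\rceil$ \\
$\rn{z}$ & $\sum_j|P_{ij}||z(j)|$ \\
$\cY,\ Z_i$ & Test space, and its basis suited to row $i$ \\
$\psi_i(j)$ & Largest $|z(j)|$ over $z\in\cY$ with $\rn z\le1$ \\
$\phi_i(j),\ [z]_i$ & $\ell_1$ norm of row $j$ of $Z_i$, and $\sum_j\phi_i(j)|z(j)|$ \\
$w_\ell,\ w$ & Weights of round $\ell$, and their sum \\
$\tilde P,\ M,\ X$ & Model, preconditioner $(I-\tilde P)^{-1}$, and error $(\tilde P-P)G$ \\
\hline
\end{tabular}
\end{center}

\end{document}
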